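# Three subspaces suffice: a transitive lattice with five elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct three closed subspaces of $\ell^2$ that are simultaneously invariant only under scalar operators. This settles the problem of the smallest transitive subspace lattice, which goes back to Halmos (1970). The construction works in every separable infinite-dimensional Banach space. A variant realizes every unital weak\*-closed operator algebra on a separable Hilbert space as the endomorphism algebra of three subspaces. We also find the least size of a transitive family of projections in every factor with separable predual, and we determine which finite connected quivers have an infinite-dimensional indecomposable Hilbert representation.

## 1. Introduction

Operators are bounded, subspaces are closed, and Hilbert spaces are complex. For a family $\mathcal F$ of linear manifolds in a Banach space $X$, let $\operatorname{Alg}\mathcal F$ be the algebra of operators leaving every member of $\mathcal F$ invariant. The family is **transitive** if $\operatorname{Alg}\mathcal F$ consists of the scalars. A system of subspaces is **indecomposable** if its algebra has no idempotents other than $0$ and $I$.

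Three subspaces form a **double triangle** if any two have zero intersection and dense sum. Together with $0$ and $X\ne0$, they then form a lattice with five elements.

### The problem and previous results

In infinite-dimensional Hilbert space, Halmos [11] gave a transitive lattice with seven elements, counting $0$ and the whole space. Harrison, Radjavi and Rosenthal [12] gave one with six elements in 1971. To my knowledge this has remained the best result, and the following question has remained open.

> Is there a transitive lattice of five subspaces in an infinite-dimensional Hilbert space? Equivalently, is there a transitive triple of subspaces?

Enomoto and Watatani [5, 6, 7] record this problem. They also ask the weaker question of whether an indecomposable triple exists in infinite dimensions.

Hadwin, Longstaff and Rosenthal [9] obtained five elements by allowing non-closed linear manifolds. For closed subspaces, the partial results were negative. A finite-dimensional indecomposable triple has ambient dimension at most two (Brenner [2]). Double triangles are not transitive if their projections lie in a finite von Neumann algebra acting on an infinite-dimensional space (Hou and Yuan [13]), or if they satisfy a certain invertibility condition (Dong, Wu and Yuan [3]).

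### New results

Both questions have affirmative answers.

**Theorem A.** *Let $X$ be a separable infinite-dimensional Banach space over $\mathbb F=\mathbb R$ or $\mathbb C$. Then $X$ has a transitive lattice with five elements, and none with fewer.*

*More precisely, let $W\subset X$ have infinite dimension and infinite codimension, and let $\varepsilon>0$. There are invertible operators $S(t)$, $t\in\mathbb F$, with the following properties.*

1. *$S(0)=I$, each $S(t)-I$ is compact, and $\|S(t)-I\|<\varepsilon$ for $|t|\le1$.*
2. *For any distinct $t_1,t_2,t_3$, the subspaces $S(t_1)W,S(t_2)W,S(t_3)W$ form a transitive double triangle.*

In finite dimensions there are only nine indecomposable triples. In infinite dimensions, classifying triples includes classifying all operators up to similarity.

**Theorem B.** *To each sequence $a=(a_l)_{l\ge1}$ of contractions on a Hilbert space $K\neq0$ one can assign an explicit double triangle $E_a(-1),E_a(0),E_a(1)$ in $\ell^2\otimes K$, with projections in $B(\ell^2)\bar\otimes W^*(a)$, such that the following holds. For sequences $a$ on $K$ and $b$ on $K'$,*
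$$
\{T: TE_a(t)\subset E_b(t)\text{ for }t=-1,0,1\}
=\{I\otimes Y: Ya_l=b_lY\text{ for all }l\}.
$$
*Consequently, every unital weak\*-closed operator algebra on a nonzero separable Hilbert space is completely isometrically isomorphic to the algebra of a double triangle.*

For projections $p_i$ in a factor $M$, put
$$\operatorname{Alg}_M(p_i)=\{T\in M:(1-p_i)Tp_i=0\text{ for all }i\}.$$
Following Bannon [1], call the family *transitive in $M$* if this algebra is $\mathbb C1$. Let $\nu(M)$ be the least size of such a family.

**Theorem C.** *Let $M\ne\mathbb C$ be a factor with separable predual. Then*
$$
\nu(M)=\begin{cases}
3,& M\text{ of type }\mathrm I_2,\ \mathrm I_\infty,\ \mathrm{II}_\infty\text{ or }\mathrm{III},\\
4,& M\text{ of type }\mathrm I_n\ (3\le n<\infty)\text{ or }\mathrm{II}_1.
\end{cases}
$$

The matrix cases are known; see [15]. For general $\mathrm{II}_1$ factors with separable predual, the previous bound was five, by [1] combined with the recent solution of the generator problem [17]. The examples of Hadwin, Shen, Wu and Yuan [10] give four in certain $\mathrm{II}_1$ factors. We do not use [17].

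An *operator range* is the range of an operator. A *Hilbert representation* of a quiver assigns a Hilbert space $H_v$ to each vertex and an operator $f_\alpha:H_u\to H_v$ to each arrow $\alpha:u\to v$. Its endomorphisms are the families of operators $(T_v)$ with $T_vf_\alpha=f_\alpha T_u$. Transitivity and indecomposability are defined through this endomorphism algebra.

**Theorem D.**

1. *For every proper dense operator range $\mathcal R\subset\ell^2$, there is a dense operator range $\mathcal R'$ such that $\{\mathcal R,\mathcal R'\}$ is transitive.*
2. *A finite connected quiver has an infinite-dimensional indecomposable Hilbert representation if and only if it is not a directed path. It has an infinite-dimensional transitive one if and only if it is neither a directed path nor a directed cycle.*

Here a single vertex counts as a directed path, and a single loop as a directed cycle. The smallest transitive family of dense operator ranges that I know of in the literature has five members [15]. Enomoto and Watatani [6, 8] treated the extended Dynkin quivers and left the Dynkin case open, even for $D_4$.

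### The idea

Our use of small weights parallels the key construction of Ma, Shi and Yang [16, Lemma 3.7]. They tilt one projection into countably many orthogonal directions, with summably small operator weights. The tilted projection then stores a whole generating sequence of a factor. They recover that sequence by taking corners and polar decompositions.

We also store countably many conditions in small tilts of one subspace. The recovery step of [16] is unavailable, because $\operatorname{Alg}\mathcal F$ is not self-adjoint. Instead we apply the same tilts with three different amplitudes $t$.

Suppose the tilted subspace contains the vector $e+tx$ and is annihilated by the functional $h+tg$. An operator $T$ leaving it invariant satisfies
$$(h+tg)\,T\,(e+tx)=0.$$
This expression is quadratic in $t$. If it vanishes at three points, then $g(Tx)=0$. With rapidly decreasing weights, countably many such conditions can be imposed at once.

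This proves Theorems A and B and the infinite cases of Theorem C. For $\mathrm{II}_1$ factors and operator ranges we again impose one condition per small perturbation, and combine the conditions by Baire's theorem.

## 2. The tilting lemma

Let $X$ and $K$ be Banach spaces, and let $W\subset X$ be a subspace. A **tilting system** consists of uniformly bounded sequences
$$e_n,x_n\in B(K,X),\qquad h_n,g_n\in B(X,K)\qquad(n\ge1),$$
together with operators $N_n\in B(X)$, such that:

- **(T1)** $e_nK\subset W$ and $h_nW=0$;
- **(T2)** $N_ke_n=0$ and $h_nN_k=0$ whenever $k<n$;
- **(T3)** $N_n^2=0$, $N_ne_n=x_n$ and $h_nN_n=-g_n$.

The $N_n$ need not be uniformly bounded. Call weights $\delta_n\in(0,1]$ **admissible** if the numbers
$$\rho_n=\sum_{k>n}\delta_k\|N_k\|\qquad(n\ge0)$$
are finite and $\rho_n/\delta_n^2\to0$.

Admissible weights exist with $\rho_0$ as small as desired. Given $\eta>0$, put $\delta_0=1$ and choose $0<\delta_n\le\delta_{n-1}$ with $\delta_n\|N_n\|\le\eta2^{-n}\delta_{n-1}^2$. Then $\rho_n\le\eta2^{-n}\delta_n^2$.

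For admissible weights and a scalar $t$, define
$$
S_n(t)=(I+t\delta_nN_n)\cdots(I+t\delta_1N_1),\qquad S_0(t)=I,
$$
$$
R_n(t)=\lim_{m\to\infty}(I+t\delta_mN_m)\cdots(I+t\delta_{n+1}N_{n+1}).
$$
The factor $I+t\delta_kN_k$ has inverse $I-t\delta_kN_k$. Since $\rho_0<\infty$, both the products and their inverses converge in norm. So $R_n(t)$ is invertible, and expanding the products gives
$$
\|R_n(t)^{\pm1}-I\|\le \exp(|t|\rho_n)-1. \tag{1}
$$
Put
$$S(t)=R_0(t)=R_n(t)S_n(t),\qquad E(t)=S(t)W.$$
Each $E(t)$ is closed, because $S(t)$ is invertible.

**Lemma 1.** *Consider tilting systems on $X$ and on $X'$, the second denoted by primes, and weights $(\delta_n)$ admissible for both. Suppose $T\in B(X,X')$ satisfies $TE(t)\subset E'(t)$ for three distinct scalars $t=t_1,t_2,t_3$. Then $\|g_n'Tx_n\|\to0$.*

*Proof.* By (T2), $S_{n-1}(t)e_n=e_n$ and $h_n'S'_{n-1}(t)^{-1}=h_n'$. By (T3), therefore,
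$$
S_n(t)e_n=e_n+t\delta_nx_n,\qquad
h_n'S_n'(t)^{-1}=h_n'(I-t\delta_nN_n')=h_n'+t\delta_ng_n'.
$$
Let $t\in\{t_1,t_2,t_3\}$. The operator $S'(t)^{-1}TS(t)$ maps $W$ into $W'$, so (T1) gives
$$
0=h_n'S'(t)^{-1}TS(t)e_n
=(h_n'+t\delta_ng_n')\,R_n'(t)^{-1}TR_n(t)\,(e_n+t\delta_nx_n). \tag{2}
$$
Consider the operator-valued polynomial
$$q_n(t)=(h_n'+t\delta_ng_n')\,T\,(e_n+t\delta_nx_n).$$
By (1), $\|R_n'(t_i)^{-1}TR_n(t_i)-T\|=O(\rho_n+\rho_n')$. The outer factors in (2) are bounded uniformly in $n$. Hence
$$\|q_n(t_i)\|=O(\rho_n+\rho_n')=o(\delta_n^2)\qquad(i=1,2,3).$$
The polynomial $q_n$ has degree at most two. Lagrange's formula for its coefficient of $t^2$ reads
$$
\delta_n^2\,g_n'Tx_n=\sum_{i=1}^3\frac{q_n(t_i)}{\prod_{j\ne i}(t_i-t_j)}.
$$
Dividing by $\delta_n^2$ proves the lemma. ∎

We need two elementary facts.

**Lemma 2.** *Let $X\neq0$ be a Banach space.*

*(a) If $Tx\in\mathbb Fx$ for all $x$ in a dense subset of the unit sphere, then $T$ is scalar.*

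*(b) If $\operatorname{Alg}\{E_1,E_2,E_3\}$ contains no rank-one operator, then the subspaces $E_1,E_2,E_3$ form a double triangle. In particular they are distinct, nonzero and proper.*

*Proof.* (a) The eigenvalues are bounded by $\|T\|$, so passing to limits gives $Tx\in\mathbb Fx$ for every $x$. A linear map with this property is scalar.

(b) Suppose $0\ne x\in E_1\cap E_2$. Take a nonzero functional $f$ vanishing on $E_3$, or any nonzero $f$ if $E_3=X$. Then $y\mapsto f(y)x$ leaves all three subspaces invariant, a contradiction.

Suppose instead that a nonzero functional $f$ vanishes on $E_1+E_2$. Take a nonzero $x\in E_3$, or any nonzero $x$ if $E_3=0$. The same formula gives a contradiction.

The other pairs are handled by symmetry. The last assertion follows from the definition of a double triangle. ∎

## 3. Proof of Theorem A

Subspaces $W$ of infinite dimension and codimension exist: take the closed span of the even terms of a basic sequence. Fix any such $W$. We build a tilting system with $K=\mathbb F$, so that $e_n,x_n$ are vectors and $h_n,g_n$ are functionals.

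Let $D$ be a countable dense subset of the unit sphere of $X$. For $x\in D$, the quotient $X/\mathbb Fx$ is separable. Hence there is a countable set $G_x$ of norm-one functionals on $X$ whose common kernel is $\mathbb Fx$. List the pairs $(x,g)$ with $x\in D$ and $g\in G_x$ as a sequence $(x_n,g_n)$ in which **each pair occurs infinitely often**. Note that $g_n(x_n)=0$.

Suppose finite-rank operators $N_1,\dots,N_{n-1}$ have been chosen. Since $W$ is infinite-dimensional, there is a unit vector
$$e_n\in W\cap\ker g_n\cap\bigcap_{k<n}\ker N_k,\qquad e_n\notin\mathbb Fx_n.$$
Since $W$ has infinite codimension, there is a norm-one functional $h_n\notin\mathbb Fg_n$ that vanishes on $W$, on $x_n$, and on the ranges of $N_1,\dots,N_{n-1}$.

Choose $v_n\in X$ with $h_n(v_n)=1$ and $g_n(v_n)=0$. The vectors $e_n,x_n$ are independent and lie in $\ker h_n$, so $e_n,x_n,v_n$ are independent. Choose a bounded functional $\alpha_n$ with
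$$\alpha_n(e_n)=1,\qquad \alpha_n(x_n)=\alpha_n(v_n)=0,$$
and define
$$N_ny=\alpha_n(y)\,x_n-g_n(y)\,v_n.$$
Then $N_nx_n=N_nv_n=0$, so $N_n^2=0$. Also $N_ne_n=x_n$ and $h_nN_n=-g_n$. Conditions (T1) and (T2) hold by the choice of $e_n$ and $h_n$.

Choose admissible weights with $\exp(\rho_0)-1<\varepsilon$. Statement 1 follows from (1) and the fact that each $N_n$ has finite rank.

Let $T$ leave three of the subspaces $E(t)=S(t)W$ invariant, for distinct values of $t$. By Lemma 1, $g_n(Tx_n)\to0$. Each pair occurs infinitely often, so $g(Tx)=0$ for all $x\in D$ and $g\in G_x$. Thus $Tx\in\mathbb Fx$ for $x\in D$, and $T$ is scalar by Lemma 2(a). By Lemma 2(b), the three subspaces form a double triangle. This proves statement 2.

Finally, a transitive lattice with at most four elements would give a transitive triple with a repeated member. Lemma 2(b) excludes this. ∎

## 4. Proof of Theorem B

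**The construction.** Extend the sequence $a$ by $a_{-1}=0$ and $a_0=I$. Fix, once and for all, a sequence $(i_n,j_n,l_n)_{n\ge1}$ of integer triples $(i,j,l)$ with $i,j\ge1$, $i\ne j$ and $l\ge-1$. We require that every such triple occurs infinitely often and that $i_n,j_n\le2n$.

Let $\iota_m:K\to\ell^2\otimes K$ be the inclusion of the $m$-th coordinate, $m\ge1$. Let $W$ be the sum of the even coordinates. Put
$$
e_n=\iota_{2n+2},\qquad h_n=\iota_{2n+1}^*,\qquad
x_n=\iota_{i_n}+\iota_{j_n}a_{l_n},\qquad
g_n=a_{l_n}\iota_{i_n}^*-\iota_{j_n}^*,
$$
$$
N_n=x_ne_n^*-h_n^*g_n,\qquad \delta_n=2^{-3^n}.
$$

Condition (T1) is clear. For $k<n$, the operator $N_k$ involves only coordinates up to $2k+2\le2n$, which gives (T2). Condition (T3) follows from $e_n^*e_n=h_nh_n^*=I$ and
$$
g_nx_n=g_ne_n=g_nh_n^*=0,\qquad e_n^*x_n=h_nx_n=e_n^*h_n^*=0.
$$
We have $\|x_n\|,\|g_n\|\le\sqrt2$ and $\|N_n\|\le3$. Hence $\rho_n\le6\delta_n^3$ for $n\ge1$, and the weights are admissible. Define $E_a(t)=S(t)W$.

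Both $S(t)$ and the projection $P_W$ lie in $B(\ell^2)\bar\otimes W^*(a)$. So does the range projection of $S(t)P_W$, which is the projection onto $E_a(t)$.

**The homomorphisms.** Suppose $TE_a(t)\subset E_b(t)$ for $t=-1,0,1$. Write $T=(T_{ij})$ as an operator matrix. Lemma 1 and the infinite repetition of each triple give
$$
b_lT_{ii}+b_lT_{ij}a_l-T_{ji}-T_{jj}a_l=0\qquad(i\ne j,\ l\ge-1).
$$
The case $l=-1$ shows that $T$ is diagonal. The case $l=0$ then shows that all diagonal entries equal one operator $Y$. The cases $l\ge1$ give $b_lY=Ya_l$.

Conversely, suppose $Ya_l=b_lY$ for all $l$. Then $I\otimes Y$ maps $W$ into $W'$ and intertwines $N_n$ with $N_n'$. It therefore intertwines $S(t)$ with $S'(t)$, and maps $E_a(t)$ into $E_b(t)$.

No operator $I\otimes Y$ has rank one. Taking $b=a$ and applying Lemma 2(b) shows that the triple is a double triangle.

**The realization of algebras.** Let $\mathcal A\subset B(L)$ be unital and weak\*-closed, with $L$ separable. It is standard that the infinite ampliation of such an algebra is reflexive, meaning that it equals the algebra of its lattice of invariant subspaces. So we may assume that $\mathcal A$ is reflexive.

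Choose invariant subspaces $L_1,L_2,\dots$ whose projections are strongly dense among all invariant projections. Then $\mathcal A=\operatorname{Alg}\{L_j\}$. On $K=L\oplus\bigoplus_jL_j$, let $a$ list the coordinate projections and the inclusions $L_j\to L$, extended by zero. The commutant of this sequence is
$$\Big\{A\oplus\bigoplus_jA|_{L_j}:A\in\mathcal A\Big\},$$
which is completely isometrically isomorphic to $\mathcal A$. ∎

Taking $K=\mathbb C$ and $a_l=0$ for $l\ge1$ gives an explicit transitive double triangle in $\ell^2$.

## 5. Proof of Theorem C

We will use the following closedness property twice.

> **(W)** If $T_j\to T$ weakly, $A_j\to A$ strongly and $B_j^*\to B^*$ strongly, and all three sequences are bounded, then $B_jT_jA_j\to BTA$ weakly.

It follows from $\langle B_jT_jA_j\xi,\eta\rangle=\langle T_jA_j\xi,B_j^*\eta\rangle$. Recall also that every sequence of contractions on a separable Hilbert space has a weakly convergent subsequence.

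### Step 1. At least three projections are needed

Let $p_1,p_2,p_3$ be transitive in $M$, with repetitions allowed. If $e,f\in M$ are nonzero projections, then $eMf$ contains a nonscalar element, because $M$ is a factor other than $\mathbb C$.

If $e=p_1\wedge p_2\ne0$, take $f=1-p_3$, or $f=1$ when $p_3=1$. If $f=1-(p_1\vee p_2)\ne0$, take $e=p_3$, or $e=1$ when $p_3=0$. In either case $eMf\subset\operatorname{Alg}_M(p_i)$, a contradiction. By symmetry,
$$
p_i\wedge p_j=0,\qquad p_i\vee p_j=1\qquad(i\ne j). \tag{3}
$$
The projections are therefore distinct, and $\nu(M)\ge3$.

### Step 2. Three suffice in $M_2(\mathbb C)$ and in infinite factors

Three distinct lines in $\mathbb C^2$ are transitive.

If $M\subset B(K)$ is infinite, then $M\cong B(\ell^2)\bar\otimes M$. Apply Theorem B to a sequence that is weak\*-dense in the unit ball of $M$. We obtain three projections in $B(\ell^2)\bar\otimes M$ whose algebra in $B(\ell^2\otimes K)$ is $I\otimes M'$. This algebra meets $B(\ell^2)\bar\otimes M$ in the scalars.

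### Step 3. Three do not suffice in the other finite factors

This step is close to [13], and adapts the rank-two operators of [14]. Let $M$ be a finite factor with $\dim M>4$ and normalized trace $\tau$. Suppose $p_1,p_2,p_3$ are transitive in $M$. By (3) and Kaplansky's formula, $\tau(p_i)+\tau(p_j)=1$ for $i\ne j$. So each $p_i$ has trace $1/2$.

Let $r\in M_3(M)$ have first row $(p_1,p_2,p_3)$ and other rows zero. Its right support $s$ lies under $d=\operatorname{diag}(p_1,p_2,p_3)$, and
$$(\mathrm{Tr}\otimes\tau)(s)\le1<\tfrac32=(\mathrm{Tr}\otimes\tau)(d).$$
A nonzero column of $d-s$ gives elements $x_i\in p_iM$, not all zero, with $x_1+x_2+x_3=0$. By (3), none of them is zero. The same argument for the projections $1-p_i$, followed by taking adjoints, gives nonzero $g_i\in M$ with $g_ip_i=0$ and $g_1+g_2+g_3=0$.

Since $M$ is a factor, there is $c\in M$ with $x_1cg_2\ne0$. The identity is a finite sum of projections of trace less than $1/2$. Multiplying $c$ on the left by one of them, we may assume that the range projection of $c$ has trace less than $1/2$. Put
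$$T=x_1cg_2-x_2cg_1.$$
Then
$$Tp_1=x_1cg_2p_1,\qquad Tp_2=-x_2cg_1p_2,\qquad Tp_3=x_3cg_1p_3,$$
so $T\in\operatorname{Alg}_M(p_i)$. Since $p_1\wedge p_2=0$ and $x_1cg_2\neq0$, we have $T\ne0$. The range projection of $T$ lies under the join of those of $x_1c$ and $x_2c$, so it has trace less than $1$. Thus $T$ is not scalar, a contradiction.

### Step 4. Four suffice in matrix algebras

We recall the classical examples. Let $V_k$ be the space of polynomials in $z$ of degree less than $k$. In $V_k\oplus V_{k+1}$, take the two summands and the graphs of $u\mapsto u$ and $u\mapsto zu$.

An operator preserving these four subspaces has the form $Y|_{V_k}\oplus Y$, where $Y(zu)=zY(u)$ for $u\in V_k$. Hence $Y(z^j)=z^jY(1)$ for $j\le k$. The case $j=k$ forces $Y(1)$ to be constant, so $Y$ is scalar.

In even dimension, use $V_{k+1}\oplus V_{k+1}$ with the two summands, the diagonal, and $\{(u,zu):u\in V_k\}$. The same argument applies.

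We also need the following density statement.

> **(G)** Among quadruples of projections of ranks $(k,k+1,k,k)$ in $M_d(\mathbb C)$, where $d=2k+1$, the transitive quadruples are dense.

To prove it, let $(r_i)$ be the projections of the odd-dimensional example. For $\gamma\in M_d(\mathbb C)^4$, consider the linear map
$$T\longmapsto\big((1-r_i)\operatorname{adj}(\gamma_i)\,T\,\gamma_ir_i\big)_{i=1}^4,$$
where $\operatorname{adj}$ is the adjugate. When the $\gamma_i$ are invertible, its kernel is the algebra of the four subspaces $\gamma_ir_i\mathbb C^d$. At $\gamma_i=I$ it has rank $d^2-1$. So some minor of that size is a nonzero polynomial in $\gamma$, and is nonzero on a dense subset of $GL_d(\mathbb C)^4$. This group maps continuously onto the set of quadruples of the given ranks, which proves (G).

### Step 5. Four suffice in $\mathrm{II}_1$ factors

Let $M$ act on $L^2(M,\tau)$. By Popa [18, Corollary 4.1], $M$ contains a hyperfinite $\mathrm{II}_1$ subfactor $R$ with $R'\cap M=\mathbb C1$. Write $R=(\bigcup_mA_m)''$, where the $A_m\cong M_{2^m}(\mathbb C)$ are increasing unital subfactors.

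Let $\mathcal P$ be the set of quadruples of projections of trace $1/2$ in $R$. It is a complete metric space for $\|\cdot\|_2$. For contractions $a\in\bigcup_mA_m$ and $b\in M$, and for $\varepsilon>0$, put
$$
C(a,b,\varepsilon)=\{p\in\mathcal P:\ |\tau((Ta-aT)b)|\ge\varepsilon\text{ for some contraction }T\in\operatorname{Alg}_M(p)\}.
$$
This set is closed, by weak compactness and (W). We show that its complement is dense.

Fix $p\in\mathcal P$. For $m\ge2$, write $2^m=2k+2$, and choose a projection $f_m\in A_m$ of rank $2k+1$. Let $\mathbb E_m$ be the trace-preserving conditional expectation onto $A_m$.

The positive contractions $f_m\mathbb E_m(p_i)f_m$ converge to $p_i$ in $\|\cdot\|_2$. So do their spectral projections for $(1/2,1]$, because
$$\|\chi_{(1/2,1]}(y)-y\|_2\le2\|y-y^2\|_2\qquad(0\le y\le1).$$
These spectral projections have ranks $2^{m-1}+o(2^m)$. Adjust their ranks to $(k,k+1,k,k)$ and apply (G). We obtain quadruples $(r_i^{(m)})$, transitive in $f_mA_mf_m$, with $\|r_i^{(m)}-p_i\|_2\to0$. Put
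$$
q_2^{(m)}=r_2^{(m)},\qquad q_i^{(m)}=r_i^{(m)}+(1-f_m)\quad(i=1,3,4).
$$
All four projections have rank $k+1$. Hence $q^{(m)}\in\mathcal P$, and $q^{(m)}\to p$.

Let $T\in\operatorname{Alg}_M(q^{(m)})$ be a contraction. Since $f_m$ commutes with each $q_i^{(m)}$, the compression $f_mTf_m$ leaves each $r_i^{(m)}$ invariant. Write
$$f_mMf_m=f_mA_mf_m\otimes(A_m'\cap M).$$
By transitivity, every slice $(\mathrm{id}\otimes\varphi)(f_mTf_m)$ is a multiple of $f_m$. Thus $f_mTf_m=f_mB$ for a contraction $B\in A_m'\cap M$. It follows that
$$T-B=(1-f_m)(T-B)+f_m(T-B)(1-f_m),$$
so $\|T-B\|_2\le4\cdot2^{-m/2}$. Once $a\in A_m$, we get $\|Ta-aT\|_2\le8\cdot2^{-m/2}$. Hence $q^{(m)}\notin C(a,b,\varepsilon)$ for large $m$, which proves density.

Now let $a$ run over systems of matrix units of all the $A_m$. Let $b$ run over a countable $\|\cdot\|_2$-dense subset of the unit ball of $M$, and let $\varepsilon$ run over the positive rationals. By Baire's theorem, some $p\in\mathcal P$ avoids all the sets $C(a,b,\varepsilon)$. For this quadruple,
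$$\operatorname{Alg}_M(p)\subset R'\cap M=\mathbb C1.$$
This completes the proof of Theorem C. ∎

## 6. Proof of Theorem D

### Part 1

Write $\mathcal R=\operatorname{ran}A$ with $A\in B(\ell^2)$. Douglas's lemma [4] says that $T$ leaves $\operatorname{ran}A$ invariant exactly when $TA=AX$ for some operator $X$.

Fix a unit vector $x\in\mathcal R$, a vector $y\perp x$, and $\varepsilon>0$. Let $C(x,y,\varepsilon)$ be the set of compact operators $B$ for which there are contractions $T,X,Y$ with
$$TA=AX,\qquad TB=BY,\qquad|\langle Tx,y\rangle|\ge\varepsilon.$$
This set is norm closed, by weak compactness and (W). We show that its complement is dense in the compact operators.

An operator range of finite algebraic codimension is closed, so $\mathcal R$ has infinite algebraic codimension. Consider finite-rank operators
$$B_0=\sum_{i=1}^r\langle\,\cdot\,,w_i\rangle u_i,$$
where the $w_i$ are orthonormal and the $u_i$ are linearly independent modulo $\mathcal R$. These are dense in the compact operators. Indeed, one can perturb the $u_i$ one at a time, since a proper linear manifold has empty interior.

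Choose a unit vector $w$ orthogonal to all the $w_i$, and put $B=B_0+\delta\langle\,\cdot\,,w\rangle x$ with $\delta>0$ small. Then $\mathcal R\cap\operatorname{ran}B=\mathbb Cx$. Any operator preserving both ranges preserves $\mathbb Cx$, so $B\notin C(x,y,\varepsilon)$.

Let $x$ run over a countable set of unit vectors in $\mathcal R$ that is dense in the unit sphere. Let $y$ run over a countable dense subset of $x^\perp$, and let $\varepsilon$ run over the positive rationals. By Baire's theorem, some compact $B$ avoids all these sets.

Suppose $T$ preserves $\mathcal R$ and $\mathcal R'=\operatorname{ran}B$. Take $X,Y$ from Douglas's lemma, and scale $T,X,Y$ to be contractions. Then $Tx\in\mathbb Cx$ for all the chosen $x$, so $T$ is scalar by Lemma 2(a).

Finally, $\mathcal R'$ is dense. Otherwise, for nonzero $u\perp\mathcal R'$ and nonzero $x\in\mathcal R$, the rank-one operator $\langle\,\cdot\,,u\rangle x$ would preserve both ranges.

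### Part 2

**Quivers that are neither directed paths nor directed cycles.** Take $A,B$ from Part 1. Replacing them by $(AA^*)^{1/2}$ and $(BB^*)^{1/2}$ keeps their dense ranges and makes them injective.

In such a quiver, some vertex has two incoming arrows or two outgoing arrows. Taking adjoints reverses all arrows and preserves transitivity. So we may assume there are distinct arrows $\alpha:u\to w$ and $\beta:v\to w$. The vertices $u,v,w$ need not be distinct.

Put $\ell^2$ at $u,v,w$ and $0$ at the other vertices. Put $f_\alpha=A$, $f_\beta=B$, and zero on the other arrows. An endomorphism satisfies $T_wA=AT_u$ and $T_wB=BT_v$. By Part 1, $T_w=\lambda I$. Injectivity then gives $T_u=T_v=\lambda I$. The representation is transitive, and hence indecomposable.

**Directed cycles.** Enomoto and Watatani proved that a directed cycle has an infinite-dimensional indecomposable Hilbert representation [6], but no infinite-dimensional transitive one [8].

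**Directed paths.** Consider an infinite-dimensional representation $H_1\to\cdots\to H_n$. Let $f$ be the sum of its arrows, acting on $\bigoplus_vH_v$. Choose $m\ge0$ with $f^m\ne0$ and $f^{m+1}=0$. Choose $x\in H_v$ with $f^mx\ne0$, and a functional $\varphi$ supported on $H_{v+m}$ with $\varphi(f^mx)=1$. Put $\theta y=\varphi(y)x$ and
$$P=\sum_{j=0}^mf^j\theta f^{m-j}.$$
The operator $P$ has finite rank and preserves each $H_u$. Moreover,
$$fP-Pf=f^{m+1}\theta-\theta f^{m+1}=0,\qquad Pf^mx=f^mx.$$
So $P$ is an endomorphism with eigenvalue $1$. Its Riesz idempotent at $1$ is a polynomial in $P$, is nonzero, and has finite rank. It is therefore a nontrivial idempotent endomorphism, and the representation is decomposable. ∎
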